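# The viscous vortex ring up to the diffusion time, uniformly in the Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the axisymmetric solution of the three-dimensional Navier–Stokes equations whose initial vorticity is a circular filament. Gallay and Šverák proved that at large Reynolds number Re it is a Gaussian ring moving at the Kelvin–Saffman speed for $\mathrm{Re}^\sigma$ advection times, with $\sigma>0$ small. They conjectured that such a description holds for $\sigma$ close to 1. We prove it up to the endpoint $\sigma=1$, at every Reynolds number, with universal constants and a smaller error in the speed.

## 1. Introduction

Let $\omega(r,z,t)e_\theta$ be the vorticity of the unique axisymmetric solution without swirl, with viscosity $\nu$ and initial datum $\omega=\Gamma\delta_{(r_0,0)}$, $\Gamma>0$ (see [FS, GS1]). Put
$$\mathrm{Re}=\frac\Gamma\nu,\qquad T_{\rm adv}=\frac{r_0^2}\Gamma,\qquad T_{\rm dif}=\frac{r_0^2}\nu=T_{\rm adv}\mathrm{Re},\qquad \varepsilon=\frac{\sqrt{\nu t}}{r_0}.$$
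With $\gamma$ denoting Euler's constant, the Kelvin–Saffman speed is
$$V(t)=\frac{\Gamma}{4\pi r_0}\Big(\log\frac1\varepsilon+\hat v\Big),\qquad \hat v=\frac32\log2+\frac{\gamma-1}2 .$$

### Previous results

The best previous result is due to Gallay and Šverák [GS3]. It assumes that Re is large and that $t\le T_{\rm adv}\mathrm{Re}^\sigma$ for a small $\sigma\in(0,\frac13)$. Then $\omega$ is within $C\Gamma\varepsilon$ in $L^1(dr\,dz)$ of a Gaussian ring moving at speed $V(1+O(\varepsilon^2+\mathrm{Re}^{-2}))$. If the speed is taken to be exactly $V$, their error is $C\Gamma\varepsilon^{1-3\sigma}$. After their Theorem 1.1 they conjecture that an approximation of this kind remains valid on times $T_{\rm adv}\mathrm{Re}^{\sigma'}$ with $\sigma'$ close to 1.

In the plane, every $\sigma<1$ has been reached for dipoles by Dolce and Gallay [DG], for general pairs by Zhang and Zhang [ZZ], and for vortex crystals by Dolce and Donati [DD]. Those proofs use expansions whose order diverges as $\sigma\to1$. For the Euler equations, Guo, Jeong and Zhao [GJZ] proved that a thin ring stays concentrated for all time. They determine its speed up to $O(\Gamma/r_0)$, without identifying the core profile.

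### The new result

**Theorem.** There is a universal constant $C$ with the following property. For all $\Gamma,r_0,\nu>0$ there is $a\in C([0,T_{\rm dif}])\cap C^1((0,T_{\rm dif}])$ with $a(0)=0$ such that, for $0<t\le T_{\rm dif}$,
$$\int_{r>0}\Big|\omega-\frac\Gamma{4\pi\nu t}e^{-\frac{(r-r_0)^2+(z-a(t))^2}{4\nu t}}\Big|\,dr\,dz\le C\Gamma\varepsilon,\tag{A}$$
$$|\dot a(t)-V(t)|\le C\frac\Gamma{r_0}\varepsilon^2,\tag{B}$$
$$\Big|\frac12\int_{\mathbb R^3}|u|^2-\frac{\Gamma^2r_0}2\Big(\log\frac1\varepsilon+\hat v-\frac32\Big)\Big|\le C\Gamma^2r_0\,\varepsilon^2.\tag{C}$$

Thus the ring stays Gaussian for a fixed fraction of the diffusion time, during which it travels a distance of order $r_0\mathrm{Re}$. This proves the conjecture, including the endpoint $\sigma'=1$.

As in [GS3, §2] and [DG], the position $a(t)$ is a modulation parameter. This is expected to be necessary, since the formal expansion of Fukumoto and Moffatt [FM] contains a nonzero correction to $V$ of exactly the order in (B).

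If $a$ is replaced by $\int_0^tV$, then (A) and (B) give the error $C\Gamma\varepsilon(1+t/T_{\rm adv})$. For $\mathrm{Re}\ge1$ and $t\le T_{\rm adv}\mathrm{Re}^\sigma$, this is at most $C\Gamma\varepsilon^{1-3\sigma}$ for every $\sigma\in[0,\frac13]$. We make no claim about non-axisymmetric perturbations.

### Method

The key idea of [ZZ] is to combine Arnold's energy with two *pseudo-momenta* adapted to the flow, in place of the coordinate moments. The first is essentially the stream function of the moving frame. The second is chosen so that its evolution involves only the first.

For the ring, with $r_0=1$, we use
$$x=\tfrac12(r^2-1)\qquad\text{and}\qquad\varrho=(1+\tfrac x2)\,z .$$
The first is controlled by conservation of impulse, and it makes the energy coercive (§5). The rate of change of the second depends, to the required order, only on quantities that the energy and impulse control (§7).

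We apply this idea directly to the nonlinear equation, with no higher-order approximate solution. Symmetrization shows that the vorticity is not much more concentrated than the heat kernel (§3). Hence it dissipates little more energy than a Gaussian ring. On the other hand, the Gaussian nearly maximizes the energy under that concentration constraint (§§4–5). The Reynolds number appears in neither inequality.

The symmetrization technique is classical [ALT], and it was applied to the Oseen vortex in [GGL]. The variational principle goes back to Kelvin, Arnold and Benjamin [B]. Energy methods for inviscid confinement appear in [BCM, GJZ, M]. The linear coercivity in Lemma 4.1 is due to [GS2].

## 2. Setting

We measure length in units of $r_0$, time in units of $T_{\rm dif}$, and vorticity in units of $\Gamma/r_0^2$. Write
$$R=\mathrm{Re},\qquad\varepsilon=\sqrt t,\qquad L=\log(1/\varepsilon),\qquad\langle y\rangle=(1+|y|^2)^{1/2}.$$
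Constants $C$ and $O(\cdot)$ are universal, while $C_R$ may depend on $R$. Until the end of §7 we assume $t\le t_0$, where $t_0$ is a small universal constant.

### The equation

The function $\eta=\omega/r$ solves
$$\partial_t\eta+R\,u\cdot\nabla\eta=\Delta\eta+\tfrac2r\partial_r\eta\quad\text{in }\mathbb R^3.\tag{2.1}$$
We use the coordinates $X=(x,z)$ with $x=(r^2-1)/2$, so that $\eta\,dX=\omega\,dr\,dz$. For $x>-\frac12$,
$$\partial_t\eta+R(\psi_x\eta_z-\psi_z\eta_x)=\partial_x^2\big((1+2x)\eta\big)+\partial_z^2\eta,\qquad\psi(X)=\int K(X,X')\eta(X')\,dX',\tag{2.2}$$
where
$$K=\frac{\sqrt{rr'}}{2\pi}F(\zeta),\qquad\zeta=\frac{(r-r')^2+(z-z')^2}{rr'},\qquad F(\zeta)=\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{2-2\cos\theta+\zeta}} .$$
We extend $\eta$ and $K$ by zero outside the half-plane. Define
$$G(\xi)=\frac{e^{-|\xi|^2/4}}{4\pi},\qquad g_{X_0}(X)=\frac1tG\Big(\frac{X-X_0}\varepsilon\Big).$$
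Since $x=(r-1)+\frac12(r-1)^2$, the measure $g_{(0,a)}dX$ differs from the Gaussian measure in (A) by $O(\varepsilon)$ in total variation.

We use the following facts from [GS1, Theorem 1.1 and §§2–3]. For $t>0$ the vorticity is positive. All derivatives of $u$ are bounded, locally uniformly in $t>0$. Moreover,
$$\int\eta\,dX\le1,\qquad\int(1+2x)\eta\,dX=1,\tag{2.3}$$
$$\omega\le\frac{C_R}te^{-\frac{(r-1)^2+z^2}{8t}},\qquad\|\eta-g_{(0,0)}\|_{L^1}\le C_R\,\varepsilon L.\tag{2.4}$$
By interpolation, $\eta$ is a Schwartz function on $\mathbb R^3$, locally uniformly in $t>0$. The size of $C_R$ will play no role.

In double integrals, a prime on a function denotes evaluation at the second variable. Put $E[h]=\frac12\iint Khh'$. The kinetic energy is $2\pi E[\eta]$, and the energy identity reads
$$\frac d{dt}E[\eta]=-\int(1+2x)\eta^2\,dX.\tag{2.5}$$

### The kernel

The function $F$ is the Legendre function $Q_{1/2}(1+\zeta/2)$. It is positive, and $F$ and $\zeta\,dF/d\zeta$ are bounded away from $\zeta=0$. Near $0$,
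$$F=F_1(\zeta)\log\zeta^{-1/2}+F_2(\zeta),\qquad F_1=1+\tfrac3{16}\zeta+O(\zeta^2),\qquad F_2(0)=c_0:=\log8-2,$$
with $F_1,F_2$ analytic.

Let $d=X-X'=|d|(\cos\alpha,\sin\alpha)$ and $\bar r=(r+r')/2$. Then
$$\zeta=|d|^2\,\frac{\bar r^{-2}\cos^2\alpha+\sin^2\alpha}{rr'}.$$
In particular $\zeta^{-1/2}\le\max(1,\bar r)^2/|d|$, which gives
$$0\le K\le\frac{\sqrt{rr'}}{2\pi}\log_+\frac1{|d|}+C\langle x\rangle^{1/2}\langle x'\rangle^{1/2}\le C\mathcal M,\qquad\mathcal M:=\langle x\rangle^{1/2}\langle x'\rangle^{1/2}\Big(1+\log_+\frac1{|d|}\Big).\tag{2.6}$$
Set $\|h\|_*=\int\langle x\rangle|h|\,dX$. Splitting the integral at $|d|=\varepsilon^3$ gives
$$\iint\mathcal M|h_1||h_2'|\le CL\|h_1\|_*\big(\|h_2\|_*+\varepsilon^4\big)\qquad\text{if }|h_2|\le1/t.\tag{2.7}$$

Near $X=X'=0$ we have
$$2\pi K=A(X,X')\log\frac1{|d|}+B(X,X',\alpha),$$
where $A=\sqrt{rr'}F_1(\zeta)$ and $B$ are smooth, and $B$ is $\pi$-periodic in $\alpha$. Let $O_n$ denote a smooth function vanishing to order $n$ at $X=X'=0$. Then
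$$\begin{aligned}A&=\sqrt{rr'}+\tfrac3{16}\Big[d_1^2\big(1-\tfrac32(x+x')\big)+d_2^2\big(1-\tfrac12(x+x')\big)\Big]+O_4,\\ B&=c_0+\tfrac12(x+x')(c_0+1+\cos^2\alpha)+O_2.\end{aligned}\tag{2.8}$$
In particular,
$$A=1+\tfrac12(x+x')-\tfrac3{16}(x^2-z^2+x'^2-z'^2)-\tfrac18xx'-\tfrac38zz'+O_3.\tag{2.9}$$

### Core variables

Given a centre $X_0$, put
$$\xi=\frac{X-X_0}\varepsilon,\qquad s=\frac{|\xi|^2}4,\qquad D_\tau=\{s<\tau\},\qquad S=\frac1{4\varepsilon}.$$
The *core* is $D=D_S=\{|X-X_0|<\sqrt\varepsilon\}$. The Gaussian tail outside $D$ contributes $O(\varepsilon^n)$, for every $n$, to the integrals below, and we absorb it without comment.

**Lemma 2.1.** Let $k=\tilde A(X,X')\log\frac1{|d|}+\tilde B(X,X',\alpha)$ be a fixed kernel. Assume that $\tilde A,\tilde B$ are smooth near $X=X'=0$, that $\tilde B$ is $\pi$-periodic in $\alpha$, that $\tilde A(0,0)=1$, and that $\tilde B(0,0,\alpha)=B_0$ is constant. If $|X_0|\le\varepsilon$, then on $D\times D$
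$$k=L\tilde A+\log\frac1{|\xi-\xi'|}+B_0+k_1,$$
where, with integration in the variables $\xi,\xi'$,
$$\int_D|k_1|G'\,d\xi'\le C\varepsilon\langle\xi\rangle^{3/2},\qquad\Big|\iint_{D^2}k_1GG'\Big|\le C(|X_0|+\varepsilon^2),$$
$$\iint_{D^2}|k_1ff'|\le C\sqrt\varepsilon\,L\,(\|f\|_1+\|f\|_2)^2 .$$

*Proof.* We have $k_1=(\tilde A-1)\log\frac1{|\xi-\xi'|}+\tilde B-B_0$. Hence
$$|k_1|\le C\varepsilon(\langle\xi\rangle+\langle\xi'\rangle)\big(1+\big|\log|\xi-\xi'|\big|\big).$$
This gives the first and third bounds. For the second, Taylor expand $\tilde A$ and $\tilde B$ at the origin. The terms linear in $(\varepsilon\xi,\varepsilon\xi')$ are odd under $(\xi,\xi')\mapsto(-\xi,-\xi')$, so they integrate to zero. ∎

Define
$$E_0[h]=\frac1{4\pi}\iint\log\frac1{|\xi-\xi'|}\,hh',\qquad E_*(t)=\frac1{4\pi}\Big(L+\hat v-\frac32\Big).$$
Under the measure $GG'$, the variable $|\xi-\xi'|^2/8$ is standard exponential. Therefore $4\pi E_0[G]=\frac12(\gamma-\log8)=\hat v-\frac32-c_0$. Lemma 2.1 and (2.9) now give
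$$E[g_{(x_0,z_0)}]=E_*+\frac L{4\pi}x_0+O(|x_0|+\varepsilon^2)\qquad\text{for }|x_0|\le\varepsilon.\tag{2.10}$$

We measure the distance to the Gaussian rings by the continuous function
$$Y(t)=t+\inf_{a\in\mathbb R}\int\sigma_a\,|\eta-g_{(0,a)}|\,dX,\qquad\sigma_a=\varepsilon+|x|+\min(|z-a|,1).$$
Note that $\sigma_a\ge\varepsilon\langle x\rangle$, and that the integral is at most $Y(t)$ for some $a$. Sections 3–6 prove that $Y(t)\le Ct$.

## 3. Comparison with the planar heat kernel

**Lemma 3.1.** There is a bounded function $\Theta$ on $\mathbb R^2$ with $|\Theta-1-x|\le C|X|^2$ such that
$$\Big(\int_{\partial\mathcal A}r\,dl\Big)^2\ge4\pi\int_{\mathcal A}\Theta(x,z-a)\,dX$$
for every $a$ and every bounded piecewise smooth domain $\mathcal A\subset\{r>0\}$. Here $dl$ is arclength in the $(r,z)$ plane.

*Proof.* We may take $a=0$. Put
$$Z=(r+iz)^2-1,\qquad q=|Z|^2,\qquad\mathcal T(r,z)=\tfrac12(1-q)_+^3Z .$$
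Where $q<1$, the singular values of $D\mathcal T$ are $|r+iz|(1-q)^3$ and $|r+iz|(1-q)^2|1-7q|$.

In that region the angle $\phi=\arg(1+Z)$ satisfies $|\phi|<\pi/2$ and $\sin^2\phi\le q$. Hence
$$\frac r{|r+iz|}=\cos\frac\phi2\ge\max\big(\sqrt{1-q},\,2^{-1/2}\big).$$
Since $(1-q)^2(7q-1)\le32/49<2^{-1/2}$ on $[0,1]$, we obtain $\|D\mathcal T\|\le r$ throughout the half-plane.

The signed area enclosed by a closed planar curve is at most its squared length divided by $4\pi$. Apply this to the images under $\mathcal T$ of the boundary curves of $\mathcal A$. Stokes' theorem gives
$$4\pi\int_{\mathcal A}\det D\mathcal T\,dr\,dz\le\Big(\int_{\partial\mathcal A}r\,dl\Big)^2.$$
Take $\Theta=r^{-1}\det D\mathcal T$, extended by zero. On its support $|\Theta|\le r\le\sqrt2$. Near $X=0$ we have $\Theta=r+O(|X|^2)=1+x+O(|X|^2)$. ∎

**Proposition 3.2.** Let $Y^*(T)=\sup_{0<t\le T}Y(t)$. For every $s>0$ and every measurable set $\mathcal A$ with $\int_{\mathcal A}dX=4\pi Ts$,
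$$\int_{\mathcal A}\eta(T)\,dX\le1-e^{-s}+\frac{CY^*(T)}{\sqrt{1+s}}.\tag{3.1}$$
Moreover,
$$T\|\eta(T)\|_\infty\le\frac1{2\pi}+\frac{CY^*(T)}{\sqrt T}.\tag{3.2}$$

*Proof.* **Step 1: level sets.** At a fixed time, for $\lambda>0$, let
$$\mu(\lambda)=\int_{\eta>\lambda}dX,\qquad I(\lambda)=-\int_{\eta>\lambda}\partial_t\eta\,dX,\qquad P(\lambda)=\int_{\eta=\lambda}r\,dl.$$
The positive regular values of $\eta$ on $\mathbb R^3$ form an open set of full measure. On that set $\mu$ is $C^1$, and $|\mu'|=\int_{\eta=\lambda}r|\nabla\eta|^{-1}dl$.

For regular $\lambda$, integrate (2.1) over $\{\eta>\lambda\}$. The transport term vanishes, and we get
$$I(\lambda)=\int_{\eta=\lambda}|\nabla\eta|\,r\,dl+2\int(\eta-\lambda)_+\big|_{r=0}\,dz.$$
By Cauchy–Schwarz, $I|\mu'|\ge P^2$ at regular values. By right continuity, $I\ge0$ for all $\lambda>0$.

Choose $a$ with $\int\sigma_a|\eta-g|\le Y$, where $g=g_{(0,a)}$, and write $\Theta_a=\Theta(x,z-a)$. The function $x$ has zero integral over every superlevel set of $g$. Lemma 3.1 and the layer-cake formula therefore give
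$$\int_0^\infty(4\pi\mu-P^2)_+\,d\lambda\le4\pi\int|1-\Theta_a||\eta-g|+4\pi\int|1+x-\Theta_a|\,g\le CY.\tag{3.3}$$

**Step 2: duality.** Let
$$N(v,t)=\sup_{|\mathcal A|=v}\int_{\mathcal A}\eta\,dX=\int_0^\infty\min(v,\mu(\lambda))\,d\lambda.$$
Let $\mathcal B$ be the centred planar disc of area $v_0=4\pi Ts$. Let $\Phi(v,t)$ be the value of $e^{(T-t)\Delta}\mathbf 1_{\mathcal B}$ on the centred circle enclosing area $v$. Then
$$p:=-\partial_v\Phi\ge0,\qquad\partial_t\Phi=4\pi\partial_v(vp).$$

The function $J(t)=\int_0^\infty Np\,dv$ is locally Lipschitz on $(0,T)$, because $\eta$ is $C^1$ in time with values in $L^1$. We have $J(T-)=N(v_0,T)$. Since $N\le1$, we also have $\limsup_{t\to0}J\le\Phi(0,0)=1-e^{-s}$.

A set realizing $N(v,t)$ lies between $\{\eta>\lambda\}$ and $\{\eta\ge\lambda\}$ for some $\lambda=\lambda(v)>0$. Almost everywhere on a level set, the first and second spatial derivatives of $\eta$ vanish, and hence so does $\partial_t\eta$. Using this same set as a competitor at time $t-h$, we find
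$$N(v,t)-N(v,t-h)\le-hI(\lambda(v))+o(h),$$
uniformly in $v$. Also, $\int N\partial_tp\,dv=\int4\pi\mu\,p(\mu)\,d\lambda$.

Change variables $v=\mu(\lambda)$ on the regular values, and discard the remaining $v$ using $I\ge0$. For almost every $t$, this and (3.3) yield
$$\frac{dJ}{dt}\le\int_0^\infty p(\mu(\lambda),t)\,(4\pi\mu-P^2)\,d\lambda\le CY(t)\sup_vp(v,t).$$

For the unit disc $\mathcal B_1$, the radial function $\phi=e^{\tau\Delta}\mathbf 1_{\mathcal B_1}$ satisfies
$$|\partial_\rho\phi|/\rho\le C\min(\tau^{-1/2},\tau^{-2}).$$
Indeed, for $\tau\ge1$ we have $|\nabla^2\phi|\le C\tau^{-2}$. For $\tau\le1$ we have $|\nabla\phi|\le C\tau^{-1/2}$ everywhere and $|\nabla^2\phi|\le C$ on $\rho\le\frac12$. By scaling, $\int_0^T\sup_vp\,dt\le C(1+s)^{-1/2}$. This proves (3.1).

**Step 3: the maximum.** Let $\eta_1=(\eta-\frac1{2\pi T})_+$. By (3.1) at time $T/2$ and the inequality $1-e^{-s}\le s$, we have $\|\eta_1(T/2)\|_1\le CY^*(T)$.

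By (2.1), $\|\eta_1\|_1$ is nonincreasing. For $n\ge2$,
$$\frac d{dt}\int_{\mathbb R^3}\eta_1^n\le-\frac{4(n-1)}n\int_{\mathbb R^3}|\nabla\eta_1^{n/2}|^2,$$
because transport contributes zero and $\frac2r\partial_r$ contributes a nonpositive term on the axis. Nash's iteration, as in [FS, Lemma 3.8], gives
$$\|\eta_1(T)\|_\infty\le CT^{-3/2}\|\eta_1(T/2)\|_1.$$
This proves (3.2). ∎

## 4. A nonlinear Arnold inequality in the plane

In this section we work in the variable $\xi$, with $s=|\xi|^2/4$. Set
$$w(s)=\frac{1-e^{-s}}{4\pi s},\qquad W(s)=\frac{e^s-1}s,\qquad\Upsilon(s)=\int_0^sw.$$
Then $w=WG$, the function $w$ is comparable to $(1+s)^{-1}$, and
$$\frac1{2\pi}\int\log\frac1{|\xi-\xi'|}G(\xi')\,d\xi'=\text{const}-\Upsilon(s).\tag{4.1}$$

**Lemma 4.1** ([GS2]). If $0\ne h\in L^2(Wd\xi)$, $\int h=0$ and $\int h\nabla G=0$, then $E_0[h]<\frac12\int Wh^2$.

*Proof.* Both forms are diagonal in the angular Fourier modes.

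On mode $n\ge1$, the operator $(-\Delta)^{-1}$ has the positive kernel $\frac1{2n}(\rho_</\rho_>)^n$ with respect to $\rho\,d\rho$. This kernel decreases strictly with $n$. By (4.1), $(-\Delta)^{-1}\partial_iG=W\partial_iG$. Schur's test with the positive function $\rho G$ gives the inequality on these modes, with equality only on the span of $\partial_1G,\partial_2G$. The hypothesis excludes the nonzero elements of that span.

On mode $0$, put $b(\tau)=\int_{D_\tau}h$. The two forms equal $\frac1{8\pi}\int b^2s^{-1}ds$ and $\frac1{8\pi}\int Wb_s^2\,ds$. The positive function $y=se^{-s}$ satisfies
$$-(Wy_s)_s=\frac ys+\frac{1-e^{-s}-se^{-s}}{s^2}>\frac ys .$$
Expanding $\int W(b_s-by_s/y)^2\ge0$ and integrating by parts gives the strict inequality for $b\neq0$. The boundary terms vanish because $b(0)=b(\infty)=0$ and $\int Wb_s^2<\infty$. ∎

Now let $0\le\Omega\le1$ and $\int\Omega\le1$. Assume that, for some $H\ge\varepsilon^2$,
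$$\int_{\mathcal A}\Omega\,d\xi\le1-e^{-\tau}+\frac H{\sqrt{1+\tau}}\qquad\text{whenever }|\mathcal A|=4\pi\tau.\tag{4.2}$$
Taking $\mathcal A=\{\Omega>\lambda\}$, and then integrating over $0<\lambda<1$, we obtain
$$\int(\Omega-\lambda)_+\le\int(G-\lambda)_++H,\qquad\int\Omega^2\le\int G^2+2H=\frac1{8\pi}+2H.\tag{4.3}$$

Define
$$f=\Omega-G,\qquad b(\tau)=-\int_{D_\tau}f,\qquad m=1-\int_D\Omega,\qquad\delta^2=H+\int_0^Sw|b|\,d\tau.$$
Thus $\delta\ge\varepsilon$ and $b(S)=m-e^{-S}$. For Lipschitz $\ell$, integration by parts gives
$$\int_D\ell(s)f\,d\xi+\ell(S)b(S)=\int_0^S\ell'(\tau)b(\tau)\,d\tau.\tag{4.4}$$

**Lemma 4.2.** There are universal constants $\delta_0,\kappa\in(0,1)$ such that, if $\delta\le\delta_0$, then
$$\|f\|_1+\|f\|_2\le C\delta,\qquad m+|b(S)|\le\frac{C\delta^2}L,\qquad|E_0[f\mathbf 1_D]|\le C\delta^2,\tag{4.5}$$
$$\int_D\langle\xi\rangle^p|f|\le C(\delta+\varepsilon^{-p/2}\delta^2)\qquad(0\le p\le2).\tag{4.6}$$
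If in addition $\int f\nabla G=0$, then
$$E_0[f\mathbf 1_D]\le(1-\kappa)\delta^2+CH.\tag{4.7}$$

*Proof.* **Step 1: the $L^2$ norm and the negative part.** Let $\lambda_\tau=e^{-\tau}/4\pi$. Then $\lambda_\tau\le w(\tau)$ and $G=\int_0^\infty\lambda_\tau\mathbf 1_{D_\tau}d\tau$. By (4.3),
$$\|f\|_2^2\le2H-2\int Gf=2H+2\int_0^\infty\lambda_\tau b\,d\tau\le C\delta^2.$$

Next set
$$\beta(\tau)=\int_{D_\tau}(\lambda_\tau-\Omega)_++\int_{D_\tau^c}(\Omega-\lambda_\tau)_+ .$$
Again by (4.3),
$$\beta(\tau)=b(\tau)+\int(\Omega-\lambda_\tau)_+-\int(G-\lambda_\tau)_+\le|b(\tau)|+H.\tag{4.8}$$

At a point where $f<0$, we have $f_-\le G$ and $\lambda_\tau\ge G\,(1-(\tau-s))$. Hence $\int_s^{s+1}(\lambda_\tau-\Omega)_+d\tau\ge f_-^2/(2G)$, and so
$$\int_{D_{S-1}}\frac{f_-^2}{(2+s)^2G}\le2\int_0^S\frac{\beta\,d\tau}{(1+\tau)^2}\le C\delta^2.$$
Use Cauchy–Schwarz on $D_{S-1}$ and $f_-\le G$ elsewhere. This gives $\int(1+s)^2f_-\le C\delta$.

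**Step 2: weighted bounds.** For $\ell\ge0$, (4.4) implies
$$\int_D\ell|f|+\ell(S)m\le\int_0^S|\ell'||b|+2\int_D\ell f_-+\ell(S)e^{-S}.$$
The choice $\ell=(1+s)^{p/2}$ proves (4.6). For $s_1\ge1$, the choice $\ell=\log_+(s/s_1)\le(s/s_1)^2$ gives
$$\int_D\log_+(s/s_1)|f|+m\log_+(S/s_1)\le C\delta^2+C\delta s_1^{-2}.\tag{4.9}$$
Taking $s_1=\sqrt S$ bounds $m$ and $b(S)$. Together with (4.6), this bounds $\|f\|_1$.

Let $\|h\|_{\log}=\int\log(2+|\xi|)|h|$. Then
$$\iint\big|\log|\xi-\xi'|\big|\,|h_1h_2'|\le C\|h_1\|_{\log}\big(\|h_2\|_{\log}+\|h_2\|_2\big).\tag{4.10}$$
Taking $s_1=1$ in (4.9) gives $\|f\mathbf 1_D\|_{\log}\le C\delta$. This completes the proof of (4.5).

**Step 3: coercivity.** Suppose (4.7) fails for every choice of constants. Then there is a sequence with $\delta_n\to0$, and hence $S_n\to\infty$, such that $h_n=f_n\mathbf 1_{D_{S_n}}/\delta_n$ satisfies
$$E_0[h_n]>1-\frac1n+\frac{nH_n}{\delta_n^2}.$$
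By (4.5), $H_n/\delta_n^2\to0$, and a subsequence of $h_n$ converges weakly in $L^2$ to some $h$.

By (4.9), for $s_1\ge2$,
$$\limsup_n\|h_n\mathbf 1_{s>s_1^2}\|_{\log}\le Cs_1^{-2}.$$
The logarithmic kernel is Hilbert–Schmidt on bounded sets. With (4.10), it follows that $E_0[h]=\lim E_0[h_n]\ge1$. The same tail bound, (4.5) and the orthogonality hypothesis give $\int h=0$ and $\int h\nabla G=0$.

Fix a large $s_1$. By Fubini and the substitution $\lambda=\lambda_\tau$,
$$\int_0^{s_1}w\beta_n\,d\tau=\int d\xi\int|\Omega_n(\xi)-\lambda|\;W\Big(\log\frac1{4\pi\lambda}\Big)\,d\lambda.$$
The inner integral runs over those $\lambda\in[\lambda_{s_1},\lambda_0]$ that lie between $G(\xi)$ and $\Omega_n(\xi)$. At points with $1/s_1\le s\le s_1-1$ and $|f_n|\le\sqrt{\delta_n}$, it equals $(\frac12+o(1))Wf_n^2$, uniformly.

The set $\{|f_n|>\sqrt{\delta_n}\}$ has measure $O(\delta_n)$, so removing it does not change the weak limit of $h_n$. Weak lower semicontinuity and (4.8) yield
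$$\frac12\int_{1/s_1\le s\le s_1-1}Wh^2\le\liminf_n\delta_n^{-2}\int_0^{s_1}w\,(|b_n|+H_n)\,d\tau\le1.$$
Letting $s_1\to\infty$ gives $\frac12\int Wh^2\le1\le E_0[h]$. This contradicts Lemma 4.1. ∎

## 5. Coercivity of the ring energy

The next statement concerns a single time.

**Proposition 5.1.** Let $\varepsilon$ be small and $\varepsilon^2\le H\le\varepsilon$. Suppose that $\eta$ vanishes for $x\le-\frac12$, satisfies (2.3), and that:

1. $0\le t\eta\le1$, and $\xi\mapsto t\eta(\varepsilon\xi)$ satisfies (4.2);
2. $\|\eta-g_{(0,a)}\|_*\le\varepsilon^{1/3}$ for some $a$;
3. $E[\eta]\ge E_*-H$.

Then there is a centre $X_0=(x_0,z_0)$ such that Lemma 4.2 applies to $\Omega(\xi)=t\eta(X_0+\varepsilon\xi)$. With $j=\int_{D^c}x_+\eta\,dX$, we have
$$\delta^2+Lj\le CH,\qquad E[\eta]\le E_*+CH,\qquad\Big|\int_Dx\eta\,dX\Big|\le\frac{CH}L,\tag{5.1}$$
$$|x_0|+\int\sigma_{z_0}|\eta-g_{(0,z_0)}|\,dX\le C\Big(\varepsilon\sqrt H+\frac HL\Big).\tag{5.2}$$

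*Proof.* **Step 1: the centre.** Choose $X_0$ to maximize $\int\eta(X)G((X-X_0)/\varepsilon)\,dX$. As a function of $(X_0-(0,a))/\varepsilon$, this integral is uniformly within $\varepsilon^{1/3}$ of $G*G$. So a maximizer exists, and $|X_0-(0,a)|\le C\varepsilon^{7/6}$. Criticality gives $\int f\nabla G=0$.

Write $g=g_{X_0}$ and $\varphi=\eta-g$. Then $\|\varphi\|_*\le C\varepsilon^{1/6}$ and $\delta^2\le\varepsilon+CL\varepsilon^{1/6}$. Thus all of Lemma 4.2 applies. Translate in $z$ so that $z_0=0$; then $|X_0|\le\varepsilon$.

We place the circulation lost through the axis at a point of the axis:
$$\hat\eta=\eta\,dX+\Big(1-\int\eta\Big)\delta_{(-1/2,0)}.$$
By (2.3), $\hat\eta$ is a probability measure with $\int x\,d\hat\eta=0$. Also $\hat\eta(D^c)=m$. Hence $|\int_Dx\eta|\le m+j$. Since $\int_Dx\eta=x_0(1-m)+\varepsilon\int_D\xi_1f$, Lemma 4.2 gives
$$|x_0|\le C(\varepsilon\delta+\delta^2/L+j).\tag{5.3}$$

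We now expand
$$E[\eta]=E[g]+\int\psi_g\varphi+E[\varphi],\qquad\psi_g=\int Kg'\,dX'.$$

**Step 2: the linear term.** By Lemma 2.1, (2.9) and (4.1), there is a constant $c_\varepsilon=\frac L{2\pi}+O(1)$ such that
$$U:=c_\varepsilon+\frac L{4\pi}x-\psi_g$$
satisfies
$$U=\Upsilon(s)+O(\varepsilon\langle\xi\rangle^{3/2})\quad\text{on }D.\tag{5.4}$$
Here we used that $L\varepsilon^2\langle\xi\rangle^2\le C\varepsilon\langle\xi\rangle$ on $D$.

Next let $x\ge-\frac12$ and $y=|X-X_0|\ge\sqrt\varepsilon$. We apply (2.6), where only the points with $|X'-X_0|\le\sqrt\varepsilon/2$ matter. For these, $|d|\ge y/2$, and $\sqrt{rr'}\le1+Cy$ if $y\le2$. Thus $2\pi\psi_g\le\log_+\frac1y+C\langle x\rangle$, and
$$2\pi U\ge L+\tfrac L2x_+-\Big[\tfrac L2\min(2y,\tfrac12)+\log_+\tfrac1y\Big]-C\langle x\rangle.$$
The bracket is at most $1+\frac L2$ if $y\le1/L$, and at most $\frac L4+\log L$ otherwise. Since $\Upsilon(S)=\frac L{4\pi}+O(1)$, we conclude that
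$$U\ge\Upsilon(S)+\frac L{8\pi}x_+-C\quad\text{on }D^c\cap\{x\ge-\tfrac12\}.\tag{5.5}$$

Because $\psi_g$ vanishes on the axis,
$$\int\psi_g\varphi=-\frac L{4\pi}x_0-\int U\,(d\hat\eta-g\,dX).$$
Insert (5.4) and (5.5), and use (4.4) with $\ell=\Upsilon$. Estimating the errors by (4.5) and (4.6), we obtain
$$\int\psi_g\varphi\le-\frac L{4\pi}x_0-\int_0^Swb-\frac L{8\pi}j+C(\varepsilon\delta+\delta^2/L).\tag{5.6}$$
By (4.2), $b(\tau)\ge-H(1+\tau)^{-1/2}$. Hence $\int_0^Swb\ge\delta^2-CH$.

**Step 3: the quadratic term.** By (2.7),
$$|E[\varphi]-E[\varphi\mathbf 1_D]|\le CL\varepsilon^{1/6}(m+j+\varepsilon^4).$$
On $D^2$ we have $A=1+O(\sqrt\varepsilon)$, so Lemma 2.1 gives
$$E[\varphi\mathbf 1_D]=E_0[f\mathbf 1_D]+O\big(Lb(S)^2+\sqrt\varepsilon L\delta^2\big).$$
With (4.5) and (4.7), this yields
$$E[\varphi]\le(1-\kappa)\delta^2+C(H+\delta^2/L+j).\tag{5.7}$$

**Step 4: conclusion.** Add (2.10), (5.6) and (5.7). The terms $\frac L{4\pi}x_0$ cancel. Using (5.3), we get
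$$-H\le E[\eta]-E_*\le-\kappa\delta^2-\frac L{8\pi}j+C\Big(H+\varepsilon\delta+\frac{\delta^2}L+j\Big).$$
For large $L$ the last two terms are absorbed. Young's inequality and $\varepsilon^2\le H$ handle $\varepsilon\delta$. This proves (5.1).

The bound on $x_0$ follows from (5.3). Finally,
$$\int\sigma_0|\eta-g_{(0,0)}|\le C\varepsilon\int_D\langle\xi\rangle|f|+C(m+j+\varepsilon^2+|x_0|),$$
which gives (5.2). ∎

## 6. Closing the estimate

**Proposition 6.1.** There are universal constants $t_0,M>0$ such that $Y(t)\le Mt$ on $(0,t_0]$, for every $R>0$. At each such time, the hypotheses of Proposition 5.1 hold with $H=Ct$.

*Proof.* By (2.4), $\int\sigma_0^2(\eta+g_{(0,0)})\le C_Rt$. Cauchy–Schwarz and (2.4) then give
$$Y(t)\le t+C_R\,t^{3/4}L^{1/2}=o(t^{2/3})\qquad(t\to0).$$
So there is a largest $T\in(0,t_0]$ such that $Y\le t^{2/3}$ on $(0,T]$.

We show by induction on $n\ge0$ that
$$Y(t)\le Y_n(t):=Mt+2^{-n}t^{2/3}\quad\text{on }(0,T].$$
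The constants $C,C_1,C_2$ below are independent of $M$ and $n$, and $t_0$ is chosen small after $M$. The case $n=0$ is clear, so assume the claim for $n$.

By Proposition 3.2, the bound (4.2) holds with $CY_n(t)$ in place of $H$. If $t_0$ is small, we also have $t\eta\le1$.

Choose $g=g_{(0,a)}$ with $\int\sigma_a|\eta-g|\le Y$. Then $\|\eta-g\|_*\le Y/\varepsilon\le\varepsilon^{1/3}$. By (4.3) and $\int xg^2=0$,
$$t\int(1+2x)\eta^2=t\int\eta^2+2t\int x(\eta^2-g^2)\le\frac1{8\pi}+CY_n(t).$$
Since $dE_*/dt=-1/(8\pi t)$, the energy identity (2.5) gives
$$\frac d{dt}(E[\eta]-E_*)\ge-\frac{CY_n}t.$$
By (2.7) and (2.10), $|E[\eta]-E_*|\le CL\varepsilon^{1/3}$, which tends to zero as $t\to0$. Integrating from $0$ yields $E[\eta]\ge E_*-CY_n(t)$.

Proposition 5.1 therefore applies with $H=C_1Y_n(t)$, which lies in $[\varepsilon^2,\varepsilon]$ for small $t_0$. By (5.2), if $L\ge4C_2$,
$$Y\le t+C_2\Big(\sqrt{tY_n}+\frac{Y_n}L\Big)\le(1+C_2^2)\,t+\tfrac12Y_n.$$
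With $M=2(1+C_2^2)$, the right side equals $Y_{n+1}$. This completes the induction.

Letting $n\to\infty$ gives $Y\le Mt$ on $(0,T]$, and the hypotheses of Proposition 5.1 with $H=C_1Mt$. If $Mt_0^{1/3}<1$, continuity forces $T=t_0$. ∎

In particular, for $t\le t_0$,
$$|E[\eta]-E_*|\le C\varepsilon^2.\tag{6.1}$$
At each such time there is a centre $X_0=(x_0,z_0)$ with $\delta\le C\varepsilon$. By (4.4)–(4.6), (5.1) and (5.2), it satisfies
$$\|f\|_1+\|f\|_2+\int_D\langle\xi\rangle^2|f|\le C\varepsilon,\qquad m+j+\Big|\int_Dx\eta\Big|\le\frac{C\varepsilon^2}L,\tag{6.2}$$
$$|x_0|+\Big|\int_Df\Big|+\Big|\int_D\Upsilon f\Big|+|E_0[f\mathbf 1_D]|\le C\varepsilon^2.\tag{6.3}$$

## 7. The second pseudo-momentum and the speed

Fix a small $c>0$ such that the representation of $K$ by $A$ and $B$ holds for $|X|,|X'|\le4c$. Let $\chi$ be smooth, equal to $1$ on $|X|\le2c$, and supported in $|X|\le3c$. Put
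$$\varrho(X)=\chi(X)\Big(1+\frac x2\Big)z,\qquad\mathcal P(a,t)=\int\varrho(x,z-a)\,\eta(X,t)\,dX.$$

### Definition of the position

By (6.2), $\mathcal P(z_0,t)=O(\varepsilon^2)$. For $|a-z_0|\le c$,
$$-\partial_a\mathcal P=\int_D\Big(1+\frac x2\Big)\eta+O(m)=1+O(\varepsilon^2/L).$$
So $\mathcal P(\cdot,t)$ has a unique zero $\tilde a(t)$ in this interval, and $|\tilde a-z_0|\le C\varepsilon^2$. Consequently
$$\|\eta-g_{(0,\tilde a)}\|_1\le C\varepsilon.\tag{7.1}$$

Continuity of $\eta$ in $L^1$ shows that $|z_0(t')-z_0(t)|\le C\varepsilon$ for $t'$ near $t$. The local branch given by the implicit function theorem therefore coincides with $\tilde a$, so $\tilde a$ is $C^1$. Comparing (7.1) with (2.4) gives $\tilde a(0+)=0$.

Fix $t$ and translate in $z$ so that $\tilde a(t)=0$. Then $|X_0|\le C\varepsilon^2$. The adjoint diffusion operator $(1+2x)\partial_x^2+\partial_z^2$ annihilates $\varrho$ on $D$. Differentiating $\mathcal P(\tilde a(t),t)=0$ and using (2.2), we find
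$$\big(1+O(\varepsilon^2/L)\big)\frac{d\tilde a}{dt}=RQ+O(\varepsilon^2/L),\qquad Q=\int(\varrho_z\psi_x-\varrho_x\psi_z)\,\eta\,dX.\tag{7.2}$$

### The symmetrized kernel

By symmetry, $4\pi Q=\iint k\,\eta\eta'$, where
$$k=\mathcal D(2\pi K),\qquad\mathcal D=\varrho_z(X)\partial_x-\varrho_x(X)\partial_z+\varrho_z(X')\partial_{x'}-\varrho_x(X')\partial_{z'}.$$

We claim that $|k|\le C\mathcal M$. If both points lie in $\{|X|\le4c\}$, this follows from the local representation of $K$, since $|\mathcal Dd|\le C|d|$. Otherwise $k$ vanishes unless one of the points lies in $\{|X|\le3c\}$. In that case $\zeta$ is bounded below, only that point is differentiated, and the bounds on $F$ and $\zeta\,dF/d\zeta$ give the claim.

By (2.7) and (6.2), it follows that
$$4\pi Q=\iint_{D^2}k\,\eta\eta'+O(\varepsilon^2).\tag{7.3}$$

Near the origin,
$$\mathcal D=(1+\tfrac x2)\partial_x-\tfrac z2\partial_z+(1+\tfrac{x'}2)\partial_{x'}-\tfrac{z'}2\partial_{z'}.$$
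Hence
$$\mathcal Dd=\tfrac12(d_1,-d_2),\qquad\mathcal D\log|d|=\tfrac12\cos2\alpha,\qquad\mathcal D\alpha=-\tfrac12\sin2\alpha.$$
So $k=A_1\log\frac1{|d|}+B_1$, where $A_1=\mathcal DA$ and $B_1=\mathcal DB-\frac12A\cos2\alpha$. By (2.8),
$$B_1(0,0,\alpha)=c_0+1+\cos^2\alpha-\tfrac12\cos2\alpha=c_0+\tfrac32.\tag{7.4}$$
The dependence on $\alpha$ has cancelled. This is the reason for the factor $1+x/2$ in $\varrho$. Without it, the speed would contain a term linear in the elliptical deformation of the core, which (6.2) bounds only by $O(\varepsilon)$.

Next, $\sqrt r=(1+2x)^{1/4}$ gives
$$\mathcal D\sqrt{rr'}=1-\tfrac14(x+x')+\tfrac34(x^2+x'^2)-\tfrac12xx'+O_3.$$
Applying $\mathcal D$ to the square bracket in (2.8) gives $-2|d|^2+O_3$. Therefore
$$A_1=1-\tfrac14(x+x')+\tfrac38(x^2-z^2+x'^2-z'^2)+\tfrac14xx'+\tfrac34zz'+O_3.\tag{7.5}$$

### Evaluation of $Q$

By (7.4) and (7.5), Lemma 2.1 applies to the symmetric kernel $k$, with $B_0=c_0+\frac32$. We integrate its four terms against $\eta\eta'$ over $D^2$.

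*The term $LA_1$.* By (6.2) and $|X_0|\le C\varepsilon^2$,
$$\int_D\eta=1+O(\varepsilon^2/L),\qquad\int_Dx\eta=O(\varepsilon^2/L),\qquad\int_Dz\eta=O(\varepsilon^2),$$
$$\int_D(x^2-z^2)\eta=O(\varepsilon^3),\qquad\int_D|X|^3\eta=O(\varepsilon^{5/2}).$$
By (7.5), this term contributes $L+O(\varepsilon^2)$.

*The logarithm.* Write $\Omega=G+f$. By (4.1) and (6.3), the contribution is $4\pi E_0[G]+O(\varepsilon^2)$.

*The constant.* It contributes $c_0+\frac32+O(\varepsilon^2)$.

*The remainder $k_1$.* By Lemma 2.1 and (6.2), its $GG'$, $Gf'$ and $ff'$ parts are all $O(\varepsilon^2)$.

Since $4\pi E_0[G]+c_0+\frac32=\hat v$, we conclude from (7.3) that
$$4\pi Q=L+\hat v+O(\varepsilon^2).\tag{7.6}$$

### Proof of the Theorem

By (7.2) and (7.6),
$$\frac{d\tilde a}{dt}=\frac R{4\pi}(L+\hat v)+e(t),\qquad|e(t)|\le C(R+1)\,t,$$
with $e$ continuous on $(0,t_0]$. Define $a$ by
$$a(0)=0,\qquad\dot a=\frac R{4\pi}(L+\hat v)+\frac R{R+1}\,e(t).$$
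Then $|\dot a-\frac R{4\pi}(L+\hat v)|\le CRt$, which is (B) in the original units. Also $|a-\tilde a|\le Ct^2$, so (7.1) holds with $a$ in place of $\tilde a$. This gives (A). Estimate (6.1) is (C).

For $t_0\le t\le1$, extend $e$ by the constant $e(t_0)$. Then (B) persists. Estimates (A) and (C) hold with a larger universal constant, because $\int\omega\,dr\,dz\le1$ and $0\le E[\eta(t)]\le E[\eta(t_0)]\le C$. ∎
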